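\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{paralist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F_2}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\fset}{\mathcal F}
\newcommand{\CDS}{\mathrm{CDS}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\cSq}{\overline{\mathrm{Sq}}{}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\ev}[1]{\langle #1\rangle}

\title{The lattice of $f$-vectors of cubical polytopes}
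\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the affine lattice spanned by the $f$-vectors of cubical $d$-polytopes for every $d$, and show that the cubical $(d-1)$-spheres, PL or not, span the same lattice. This settles three questions of Babson and Chan; the lattice was previously known for $d\le4$. Every cubical polytope of dimension at least $4$ has an even number of vertices. Either all face numbers are even or exactly two are odd, and the second case occurs precisely in the dimensions $2^b+1$ and $4,7,8,11,15,19,23,31,63,127$.

For the examples we realize every bordism class of codimension one immersions in a sphere by a cubical polytope. These polytopes can be glued, and the resulting semigroup of $f$-vectors contains all points of the lattice in a translated cone of full dimension.
\end{abstract}

\section{Introduction}

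A convex $d$-polytope is \emph{cubical} if all its facets are combinatorial cubes. More generally, a \emph{cubical $n$-sphere} is a regular cell decomposition of $S^n$ into combinatorial cubes; it need not be piecewise linear (PL). We always put $n=d-1$, and we identify the \emph{$f$-vector} $(f_0,\dots,f_n)$ of face numbers with the polynomial $f(t)=\sum f_it^i$. Let
\[
 \fset(\mathcal P^d_c)\ \subseteq\ \fset(\mathcal S^{d-1}_c)\ \subset\ \Z^d
\]
be the $f$-vector sets of the cubical $d$-polytopes and of the cubical $(d-1)$-spheres. Both have the same affine hull $\CDS_d$, which has dimension $\lfloor d/2\rfloor$ and is cut out by the cubical Dehn--Sommerville equations.

For general and for simplicial polytopes, Ziegler \cite{Zi} proved that the affine lattice $\aff_\Z\fset$ spanned by the $f$-vectors consists of all integer points of their affine hull. For cubical polytopes this is false, and the following was known.
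\begin{compactitem}
\item Blind \& Blind \cite{BB} showed that $f_0$ is even if $d\ge4$ is even.
\item Babson \& Chan \cite{BC} showed that all further congruences are parity conditions, found a second one for even $d\ge6$, and translated the problem for PL spheres into one about immersions. Theorems of Eccles \cite{E1,E2} and Lannes \cite{La} then tie the parity of the number of facets of a PL sphere to the Hopf and Kervaire invariants.
\item Schwartz \& Ziegler \cite{SZ} constructed a cubical $4$-polytope with an odd number of facets, which completed the description of the lattice for $d=4$.
\end{compactitem}
Babson and Chan close their paper with three questions. Do their parity results need the PL hypothesis? Can cubical spheres of even dimension (beyond the familiar dimension $2$) have an odd number of vertices? What are all the congruences in dimension $n\ge4$? Our main result answers these, for spheres and for polytopes. Set
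\[
o_d(t):=\begin{cases}
 t^{d-2}+t^{d-1}&\text{for } d=2,4,8,\\
 t^{d-3}+t^{d-1}&\text{for } d=3,7,15,31,63,127,\\
 t^2+t^4&\text{for } d=2^b+1,\ b\ge2,\\
 t^4+t^6&\text{for } d=11,19,\\
 t^{12}+t^{14}&\text{for } d=23,\\
 0&\text{for all other } d.
\end{cases}
\]

\begin{theorem}\label{thm:main}
For every $d\ge2$,
\[
 \aff_\Z\fset(\mathcal P^d_c)=\aff_\Z\fset(\mathcal S^{d-1}_c)=\Lambda_d:=
 \{f\in\CDS_d\cap\Z^d:\ f(t)\equiv0\ \text{ or }\ f(t)\equiv o_d(t)\pmod 2\}.
\]
\end{theorem}

For example,
\begin{compactitem}
\item $f_0$ and $f_1$ are even for all $d\ge4$;
\item cubical $5$-polytopes satisfy $f_2\equiv f_4\pmod2$, and both parities occur;
\item all face numbers of a cubical $6$-polytope are even;
\item cubical $d$-polytopes with an odd number of facets exist if and only if $d$ is one of $2$, $3$, $4$, $5$, $7$, $8$, $15$, $31$, $63$, $127$.
\end{compactitem}
We know of no earlier cubical polytope with an odd face number for $d\ge5$. The existence statement for $d=127$ uses the preprint \cite{LWX}; no other case depends on it.

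The additive point of view in the corollaries of Section~\ref{sec:polytopes} comes from \cite{Zi}: certain polytopes are ``adapters,'' which can be glued, so that their $f$-vectors form a semigroup. We show that local modifications of zonotopes give cubical adapters with every possible parity. Their semigroup then fills out $\Lambda_d$ inside a cone.

Section~\ref{sec:even} treats the even part of the lattice. Section~\ref{sec:walls} attaches a stable homotopy class to a cubical sphere and proves a congruence for double points. In Section~\ref{sec:parity} we show that a single invariant of this class controls all parities, and in Section~\ref{sec:dimensions} we find the dimensions where it can be nonzero. The polytopes are constructed and glued in Section~\ref{sec:polytopes}.

\section{The even lattice}\label{sec:even}

Let $K$ be a cubical $n$-sphere, and identify its $k$-faces with $[-1,1]^k$, compatibly with inclusions. Take one copy of a face $F$ for each set $S$ of $r$ coordinate directions of $F$. Glue $(F',S)$ into $(F,S)$ whenever $F'$ is a face of $F$ that has the directions $S$. The result is a bundle $B_r\to\Delta_r$ with fibre $[-1,1]^r$, where $\Delta_r$ consists of the midcubes $\{z_i=0\text{ for }i\in S\}$. Its structure group is the group $G_r$ of signed permutations. Here $\Delta_0=K$, and $\Delta_1$ is the derivative complex of \cite{BC}.

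The open bundle $B_r^\circ$ maps to $K$ by a local homeomorphism. Hence $\Delta_r$ is a compact polyhedral homology manifold of dimension $n-r$. Its Euler characteristic is $\chi_r=\sum_k(-1)^{k-r}\binom krf_k$, which means that
\begin{equation}\label{eq:chi}
 f(t)=\sum_{r=0}^n\chi_r\,s^r,\qquad s:=1+t.
\end{equation}
In these coordinates $\CDS_d$ is given by $\chi_0=1+(-1)^n$ and by $\chi_r=0$ for odd $n-r$. The remaining $\chi_r$, with $r\ge1$ and $n-r$ even, are free integer coordinates on $\CDS_d\cap\Z^d$.

\begin{lemma}[Babson \& Chan \cite{BC}]\label{lem:even}
The $f$-vectors of the cubical $d$-zonotopes span the affine lattice $\CDS_d\cap(2\Z)^d$.
\end{lemma}

\begin{proof}
For a zonotope with $N\ge d$ generic generators, $\Delta_r$ consists of $\binom Nr$ spheres, so the free coordinates are $2\binom Nr$. The $j$-th difference with respect to $N$ has coordinates $2\binom N{r-j}$. As $j$ runs through the free indices, these vectors form twice a unitriangular matrix.
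\end{proof}

\section{Wall systems and double points}\label{sec:walls}

From now on cohomology has coefficients $\F$ unless stated otherwise, and we allow infinite sums of classes of increasing degrees. Stable homotopy is localized at $2$. We write $\RP$ for $\RP^\infty\simeq MO(1)$ and $x$ for the generator of $H^1(\RP)$.

\subsection{The class of a cubical sphere}

For a connected based space $Y$, let $C(Y)$ be the space of finite subsets of $\R^\infty$ with labels in $Y$, where a point disappears when its label is the base point. Then $\pi_nC(Y)=\pi_n^S(Y)$. Let $D_rY=(E\Sigma_r)_+\wedge_{\Sigma_r}Y^{\wedge r}$. The James--Hopf map $j_r:C(Y)\to C(D_rY)$ replaces a configuration by the collection of its $r$-subsets. Together these maps split $C(Y)$ stably as $\bigvee_{r\ge1}D_rY$; see \cite{CMT}. For $y\in\widetilde H^*(D_rY)$ let $[y]\in H^*(C(Y))$ be the corresponding class, so that $\ev{[y],\beta}=\ev{y,j_r\beta}$.

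We abbreviate $C=C(\RP)$ and $D_r=D_r\RP$. The space $D_r$ is the Thom space of the signed permutation representation $\nu$ over $BG_r$. We write $w=w(\nu)=\prod(1+x_l)$ with formal roots $x_1,\dots,x_r$, and $U=x_1\cdots x_r$ for the Thom class. Put $\bar w=1/w$ and
\[
 Y_r:=U\bar w=\prod_{l=1}^r\frac{x_l}{1+x_l}.
\]

\begin{definition}[Wall systems]
A \emph{wall system} on $S^n$ consists of a manifold $X$ with a local homeomorphism $\pi:X\to S^n$, a line bundle $L$ on $X$ with structure group $\{\pm1\}$, and a continuous section $\ell$ of $L$ with compact zero set.
\end{definition}

Choose a compact neighbourhood of the zero set, embed it in $\R^\infty$, and scale $\ell$ so that $|\ell|\ge1$ on its boundary. Label each of its points $u$ by the image of $\ell(u)$ in $MO(1)$, where vectors of length at least $1$ are the base point. Sending $z\in S^n$ to its labelled preimages gives a map $S^n\to C$, and thus a \emph{class} in $\pi_n^S(\RP)$.

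The class is additive under disjoint unions. It does not change if we shrink $X$ around the zero set, or deform $\ell$ while its zeros stay in a compact set. Every element of $\pi^S_n(\RP)$ is the class of a smooth closed immersed hypersurface, with $X$ its normal bundle and $\ell$ the tautological section (Wells \cite{We}, Koschorke \& Sanderson \cite{KS}).

A cubical sphere $K$ has the wall system $X=B_1^\circ$, with the fibre coordinate as its section. We call its class $\alpha(K)$. It depends on an orientation of $K$ only up to sign. For PL spheres this is the bordism class studied by Funar \cite{Fu}.

\begin{lemma}\label{lem:wu}
For $r\ge1$ we have $\chi_r\equiv\ev{[Y_r],\alpha(K)}\pmod 2$.
\end{lemma}

\begin{proof}
The class $j_r\alpha(K)$ factors through a stable map from $K$ to the Thom space of $B_r$. This map sends the fundamental class to the sum of all top cells. So $\ev{[Y_r],\alpha(K)}=\ev{\bar w,[\Delta_r]}$.

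Steenrod squares vanish on a sphere, hence $\ev{w\,\Sq\,u,[\Delta_r]}=\ev{u,[\Delta_r]}$ for all $u\in H^*(\Delta_r)$. Replacing $u$ by $u\,\Sq^{-1}\bar w$ shows that $v=\Sq^{-1}\bar w$ is the Wu class of $\Delta_r$. The top component of $\bar w=\Sq\,v$ is therefore $0$ in odd dimensions and $v_j^2$ in dimension $2j$. By Poincar\'e duality it evaluates to $\chi_r$ modulo $2$.
\end{proof}

\subsection{A congruence for double points}

We recall the cohomology of $D_2Y$. Let $c$ be the generator of $H^1(B\Sigma_2)$. Then $\widetilde H^*(D_2Y)$ is spanned by the transfers $\tr(y\otimes y')$ and the classes $N(y)c^j$, where $N$ is Steenrod's external square. It is detected on the two subspaces $Y\wedge Y$ and $(B\Sigma_2)_+\wedge Y$. On these, $\tr(y\otimes y')$ restricts to $y\otimes y'+y'\otimes y$ and to $0$, and for $y$ of degree $m$ the class $N(y)$ restricts to $y\otimes y$ and to $\sum c^{m-i}\Sq^iy$. In particular,
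\begin{equation}\label{eq:nishida}
 \Sq\big(N(y)c^j\big)=\sum_iN(\Sq^iy)\,c^j(1+c)^{m-i+j}\qquad\text{for }j\ge1.
\end{equation}
The following facts are classical.

\begin{lemma}\label{lem:double}
Let $\beta\in\pi_n^S(Y)$ and $y\in\widetilde H^m(Y)$.
\begin{compactenum}[\rm(a)]
\item $\ev{\tr(y\otimes y'),j_2\beta}=\ev{yy',\beta}$ for all $y'\in\widetilde H^{n-m}(Y)$.
\item If $n\ge2m$, then in the mapping cone of $\beta$ the class $\Sq^{n+1-m}y$ is $\ev{N(y)c^{n-2m},j_2\beta}$ times the class of the new cell.
\item If $n=2m$ with $m$ even, the Pontryagin square satisfies $\ev{\mathfrak P(y),\beta}=2\ev{N(y),j_2\beta}$ in $\Z/4$.
\end{compactenum}
\end{lemma}

\begin{proof}
Part (a) holds since $[y][y']=[yy']+[\tr(y\otimes y')]$ and products vanish on $S^n$.

The diagonal map $\Sigma^lD_2Y\to D_2\Sigma^lY$ carries $j_2\beta$ to $j_2\Sigma^l\beta$, and it pulls $N(\Sigma^ly)$ back to $\Sigma^l(N(y)c^l)$. So in (b) we may also assume $n=2m$. By naturality we may take $Y=K(\Z/2,m)$. Then $\pi^S_{2m}(Y)=\Z/2$, detected by $\Sq^{m+1}$ in the mapping cone (Brown \cite{Br}). Whitney's immersion of $S^m$ in $\R^{2m}$ has one double point, so it gives an element with $\ev{N(y),j_2\beta}=1$, which must be the generator. For even $m$ its normal Euler number is $\pm2$, and modulo $4$ this is $\ev{\mathfrak P(y),\beta}$.
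\end{proof}

The space $D_2D_r$ is the Thom space of a $2r$-plane bundle. Let $Z_r$ be its Thom class divided by its total Stiefel--Whitney class. Geometrically, $Z_r$ measures the Euler characteristic of the double point manifold of an immersion of codimension $r$. For $n=2r$ the next result is a case of the congruence of Whitney and Mahowald \cite{M64}.

\begin{proposition}\label{prop:WM}
Let $r\ge2$ be even, let $4\mid n$, and let $\beta\in\pi_n^S(D_r)$. Then
\[
 \ev{Z_r,j_2\beta}=\ev{Uw_1w_{r-1}\bar w^2,\beta}.
\]
\end{proposition}

\begin{proof}
Write $n=2k$. We may assume $k\ge r$, since otherwise both sides vanish. Let $y_i\in H^i(MO(r))$ be the component of $Y_r$ of degree $i$. It is the sum of all monomials of degree $i$ whose $r$ exponents are positive. As $r$ is even, $\Sq^1y_i=y_{i+1}$ for even $i$, and $\Sq^1y_i=0$ for odd $i$. Restriction to the two detecting subspaces gives
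\[
 Z_r=\sum_iN(y_i)(1+c)^{-i}+\sum_{i<j}\tr(y_i\otimes y_j).
\]
For $i<k$ the class $N(y_i)c^{n-2i}$ vanishes on $j_2\beta$, by \eqref{eq:nishida}. Indeed, for even $i$ it equals $\Sq^1(N(y_i)c^{n-2i-1})$. For odd $i$ it equals $\Sq^2(N(y_{i-1})c^{n-2i})$ plus a multiple of $N(y_{i-1})c^{n-2i+2}$. With $u_0:=\sum_{i<k}y_iy_{n-i}$, Lemma~\ref{lem:double}(a) now yields
\begin{equation}\label{eq:Z}
 \ev{Z_r,j_2\beta}=\ev{N(y_k),j_2\beta}+\ev{u_0,\beta}.
\end{equation}

The integral Bockstein of $\mathfrak P(y_k)$ reduces modulo $2$ to $y_ky_{k+1}+\Sq^ky_{k+1}$; see \cite{Bro}. Suppose that $u\in H^n(MO(r))$ satisfies
\begin{equation}\label{eq:u}
 \Sq^1u=y_ky_{k+1}+\Sq^ky_{k+1}.
\end{equation}
Then the integral Bockstein of $\mathfrak P(y_k)+2u$ is a torsion class divisible by $2$. All torsion in $H^*(MO(r);\Z)$ has order $2$ (\v Cadek \cite{Ca}), so $\mathfrak P(y_k)+2u$ lifts to an integral class. It vanishes on $\beta$, which has finite order because $D_r$ is rationally acyclic. Lemma~\ref{lem:double}(c) then gives $\ev{N(y_k),j_2\beta}=\ev{u,\beta}$. By \eqref{eq:Z} it remains to check \eqref{eq:u} for
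\[
 u:=u_0+Uw_1w_{r-1}\bar w_{k-r}^2+\Sq^2\big(Uw_{r-2}\bar w_{k-r}^2\big).
\]

We have $\Sq^1u_0+y_ky_{k+1}=\sum_{i\le k}y_iy_{n+1-i}$. A monomial with positive exponents $\gamma_l$ occurs here $\frac12\prod(\gamma_l-1)$ times. This number is odd exactly if there is only one odd exponent and it is $3$ modulo $4$. On the other hand, $\Sq^ky_{k+1}$ is the sum of the monomials with only one odd exponent, congruent to $1$ modulo $4$. Hence
\[
 \Sq^1u_0+y_ky_{k+1}+\Sq^ky_{k+1}=Uw_{r-1}\bar w_{k-r+1}^2 .
\]
The Adem relations give $\Sq^1\Sq^{r-1}U=0=\Sq^3\Sq^{r-2}U$. Also $\Sq^1\bar w_{k-r}=\bar w_{k-r+1}+w_1\bar w_{k-r}$. So $\Sq^1$ maps the other two summands of $u$ to $Uw_{r-1}w_1^2\bar w_{k-r}^2$ and to $Uw_{r-1}(\bar w_{k-r+1}+w_1\bar w_{k-r})^2$. This proves \eqref{eq:u}.
\end{proof}

\section{The parities of the face numbers}\label{sec:parity}

We read off the numbers $\chi_r$ from the homology class of $S^n\to C$. This way of studying multiple points goes back to Eccles \cite{E1,E2}; see also \cite{AE}.

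\subsection{A single invariant}

Let $\mathcal A$ be the Steenrod algebra and $\Ext^s(Y)=\Ext^s_{\mathcal A}(\widetilde H^*(Y),\F)$. We use the following result; see Cohen, Lin \& Mahowald \cite{CLM}.
\begin{quote}
$(*)$ \emph{For $s\le2$, $\Ext^s(\RP)$ is generated over $\Ext(S^0)$ by the classes $\hat h_a\in\Ext^0$ dual to $x^{2^a-1}$, $a\ge1$, and by classes $\hat c_i\in\Ext^2$ in the stems $11\cdot2^i-3$, $i\ge0$.}
\end{quote}
Let $\alpha\in\pi_n^S(\RP)$. For odd $n$ we put $e(\alpha):=\ev{x^n,\alpha}$.

For even $n$ we have $\ev{x^n,\alpha}=0$, as $x^n=\Sq^1x^{n-1}$. So the mapping cone of $\alpha$ defines an element of $\Ext^1(\RP)$. For $1\le m\le n/2$ let $e_m\in\F$ record whether $\Sq^{n+1-m}x^m\ne0$ in this cone. The functional $e_m$ is nonzero on $\hat h_ah_b$ exactly if $m=2^a-1$ and $n+1-m=2^b$. By $(*)$, therefore, $e_m=0$ unless
\begin{equation}\label{eq:ab}
 n=2^a+2^b-2\quad\text{with }1\le a\le b,\qquad m=2^a-1 .
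\end{equation}
The pair $(a,b)$ is determined by $n$. If it exists, we fix this $m$ and put $e(\alpha):=e_m$. If not, we put $m:=1$ and $e(\alpha):=0$.

\begin{theorem}\label{thm:parity}
Let $K$ be a cubical $n$-sphere, $n\ge1$, and let $e=e(\alpha(K))$. Then, modulo $2$,
\[
 f(t)\equiv\begin{cases}
 e\,(t^{n-1}+t^n)&\text{if $n$ is odd},\\
 e\,(t^{2m-2}+t^{2m})&\text{if }n\equiv2\pmod4,\\
 e\,(t^2+t^4)&\text{if }n\equiv0\pmod4.
 \end{cases}
\]
\end{theorem}

For PL spheres, the parity of $f_n$ is the subject of the theorems of Eccles and Lannes.

\subsection{Computing with orbits}

Let an elementary abelian $2$-group $V$ act by signed permutations on a finite set $\Omega$. This gives a map $BV\to BG_{|\Omega|}\to C$, with labels in the zero section.

These maps together detect $H^*(C)$. Indeed, for $y\in\widetilde H^*(D_r)$ the class $[y]$ vanishes on $BG_{r'}$ for $r'<r$, and on $BG_r$ it is the restriction of $y$ to the zero section. This restriction is injective, since $BO(1)_+\to MO(1)$ is onto in homology and extended powers preserve this property. Finally $H^*(BG_r)$ is detected by elementary abelian subgroups, as the Sylow $2$-subgroups of $G_r$ are products of iterated wreath products of $\Z/2$ (Quillen \cite{Qu}).

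The restriction of $[y]$ to $BV$ is a transfer from the covering by $r$-subsets of $\Omega$. Transfers from proper subgroups of $V$ are zero, so \emph{only the $V$-invariant subsets contribute}. The representation belonging to an orbit $O\subseteq\Omega$ is induced from a character. Its characters thus form a coset $x+W_O$ in $H^1(V)$ with $|W_O|=|O|$; here $x$ depends on $O$. For a power series $g$ without constant term, possibly with parameters, we conclude that
\begin{equation}\label{eq:product}
 \Psi_g:=1+\sum_{r\ge1}\big[g(x_1)\cdots g(x_r)\big]
 \qquad\text{restricts to}\qquad
 \prod_O\Big(1+\prod_{v\in W_O}g(x+v)\Big).
\end{equation}
We will describe classes on $C$ by their restrictions.

For an orbit of size $2$ we write $W_O=\{0,c\}$ and $U=x(x+c)$. The universal example is $V_0=\{\pm1,\pm\tau\}\subset G_2$, where $\tau$ exchanges the coordinates. If $\theta(U,c)$ is divisible by $Uc$, then $\sum_{|O|=2}\theta(U,c)$ is the class $[\theta]$. Similarly $\sum_{|O|=1}\theta(x)=[\theta]$ if $\theta(0)=0$.

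\begin{lemma}\label{lem:short}
Let $n$ be even. For $y\in\widetilde H^*(D_1)$ we have $\ev{[y],\alpha}=0$. For $y\in\widetilde H^*(D_2)$ the number $\ev{[y],\alpha}$ is $e(\alpha)$ times the coefficient of $U^mc^{n-2m}$ in the restriction of $y$ to $V_0$.
\end{lemma}

\begin{proof}
The first claim is $\ev{x^n,\alpha}=0$. The classes $\tr(x^i\otimes x^j)$ restrict to zero on $V_0$, and they vanish on $j_2\alpha$ by Lemma~\ref{lem:double}(a). The class $U^ic^{n-2i}=N(x^i)c^{n-2i}$ evaluates to $e_i$ by Lemma~\ref{lem:double}(b).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:parity}}

We compute modulo $2$ and write $\ev{\Theta}$ for $\ev{\Theta,\alpha(K)}$. Products of classes of positive degrees evaluate to zero. So $\ev{\Phi\Phi'}=\ev\Phi+\ev{\Phi'}$ and $\ev{\Phi\Theta}=\ev\Theta$ whenever $\Phi,\Phi'$ have constant term $1$ and $\Theta$ has constant term $0$.

Let $g(x)=sx/(1+x)$ and $\Psi=\Psi_g=\prod_O(1+A_O)$, where $A_O=\prod_{v\in W_O}g(x+v)$. By \eqref{eq:chi} and Lemma~\ref{lem:wu} we have $f(t)=\sum\chi_rs^r=\ev\Psi$. The parameter $s$ enters $A_O$ only as the factor $s^{|O|}$, and
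\[
 \frac{A_O}{1+A_O}=\frac{sx}{1+tx}\quad\text{for }|O|=1,\qquad
 \frac{A_O}{1+A_O}=\frac{s^2U}{1+c+t^2U}\quad\text{for }|O|=2 .
\]

\smallskip\noindent\emph{Step 1: $n$ odd.}
Put $B(x)=x/(1+tx)$. Then $\partial\Psi/\partial s=\Psi\cdot[B]$, so $\sum_{r\text{ odd}}\chi_rs^{r-1}=e\,t^{n-1}$. The other $\chi_r$ vanish, which settles this case. From now on $n$ is even, so only even $r$ matter.

\smallskip\noindent\emph{Step 2: $r\equiv2\pmod4$.}
The coefficient of $\varepsilon^2$ in $\Psi(s+\varepsilon)/\Psi(s)$ is
\[
 \sum_{\text{pairs of fixed points}}B(x)B(x')\ +\sum_{|O|=2}\frac U{1+c+t^2U}.
\]
The difference $\theta$ of $U/(1+c+t^2U)$ and $B(x)B(x+c)=U/(1+tc+t^2U)$ is divisible by $Uc$. So the displayed class is $[B(x_1)B(x_2)+\theta]$, and Lemma~\ref{lem:short} gives
\begin{equation}\label{eq:two}
 \sum_{r\equiv2\ (4)}\chi_rs^{r-2}=e\binom{n-m-1}{m-1}t^{2m-2}=e\,t^{2m-2}.
\end{equation}
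Here we used that $\binom{2^b-2}{2^a-2}$ is odd.

\smallskip\noindent\emph{Step 3: $4\mid r$ and $n\equiv2\pmod4$.}
Now $\Delta_r$ has dimension $4l+2$. Wu's formula $\Sq^2\bar w_{4l}=\bar w_2\bar w_{4l}+\bar w_{4l+2}$ and the identity $v_2=\bar w_2+\bar w_1^2$ give $\chi_r=\ev{[w_1^2Y_r]}$. The sum of $s^r[w_1^2Y_r]$ over all $r$ is the coefficient of $\varepsilon$ in $\Psi_{g(x)(1+\varepsilon x^2)}$. Note that
\[
 \omega_O:=\sum_{v\in W_O}(x+v)
\]
equals $x$ for $|O|=1$, equals $c$ for $|O|=2$, and vanishes for larger orbits. So this coefficient is
\[
 \Psi\cdot\Big(\sum_{|O|=1}\frac{sx^3}{1+tx}+\sum_{|O|=2}\frac{s^2c^2U}{1+c+t^2U}\Big).
\]
By Lemma~\ref{lem:short} it evaluates to $0$ or to $s^2t^{2m-2}$. As $m$ is odd, all exponents of $s$ in the latter are $2$ modulo $4$. Hence $\chi_r=0$ for $4\mid r$, and \eqref{eq:two} gives $f(t)=e\,s^2t^{2m-2}$, as claimed.

\smallskip\noindent\emph{Step 4: halving $r$.}
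We claim that
\begin{equation}\label{eq:half}
 \chi_{2r}=\ev{Z_r,\,j_2j_r\alpha(K)}\qquad\text{for }r\ge1.
\end{equation}
With $[Y_0]:=1$, this follows once we show $\ev\Gamma=0$ for
\[
 \Gamma:=\sum_{0\le r<r'}s^{r+r'}[Y_r][Y_{r'}]+\sum_{r\ge1}s^{2r}j_r^*[Z_r].
\]
The restriction of $\Gamma$ is a sum over the $V$-invariant unordered pairs $\{S,S'\}$ of distinct subsets of $\Omega$. The summand is the product of $g$ over the characters of $\nu_S\oplus\nu_{S'}$. There are two kinds of pairs.
\begin{compactitem}
\item Both sets are invariant. We then put $c=0$.
\item The sets are exchanged, and their stabilizer is the kernel of a character $c\ne0$. Then $S$ meets an orbit $O$ in $\emptyset$, in $O$, or (only if $c\in W_O$) in one of two halves of $O$.
\end{compactitem}
In both cases an orbit in the symmetric difference contributes the factor $A_O$. An orbit in $S\cap S'$ contributes $A_OA_O^c$, where $A_O^c=\prod_{v\in W_O}g(x+v+c)$. If $c$, the intersection, and the $i\ge1$ orbits of the symmetric difference are given, there are $2^{i-1}$ such pairs. So only $i=1$ counts, and
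\[
 \Gamma=\sum_O\sum_{c\in W_O}A_O\prod_{O'\ne O}(1+A_{O'}A_{O'}^c).
\]
Expand $\Psi_{g(x)g(x+\varepsilon)}=\sum_j\varepsilon^j\Psi^{(j)}$. Since $A_O^c=A_O$ for $c\in W_O$, we get
\[
 \Gamma=\sum_{j\ge0}\Psi^{(j)}\Theta_j,\qquad
 \Theta_j:=\sum_O\frac{A_O}{1+A_O^2}\sum_{c\in W_O}c^j .
\]
Only fixed points contribute to $\Theta_0$, so the term $j=0$ evaluates to zero by Lemma~\ref{lem:short}.

For $j\ge1$ we must check that $\Theta_j$ is a class on $C$. Let $p_j$ be the $j$-th power sum in the Stiefel--Whitney roots of the unsigned permutation representation. Then
\[
 \Psi^{-1}\sum_r[p_j\,g(x_1)\cdots g(x_r)]=\sum_O\frac{A_O}{1+A_O}\sum_{c\in W_O}c^j,
\]
and adding the same expression for $g^2$ gives $\Theta_j$. Neither $\Theta_j$ nor $\Psi^{(j)}$ has a constant term, so their product evaluates to zero. This proves \eqref{eq:half}.

\smallskip\noindent\emph{Step 5: $4\mid n$.}
For even $r$, Proposition~\ref{prop:WM} and \eqref{eq:half} give $\chi_{2r}=\ev{[Uw_1w_{r-1}\bar w^2]}$, with the class taken on $D_r$. The sum of these classes over all $r$, weighted by $s^{2r}$, is the coefficient of $\varepsilon\delta$ in $\Psi_{g'}$, where
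\[
 g'(x):=\frac{s^2x(x+\varepsilon)(1+\delta x)}{(1+x)^2},\qquad\varepsilon^2=\delta^2=0.
\]
Dividing $\Psi_{g'}$ by $\Psi^2$ does not change the value of this coefficient. Put $\kappa_O=\sum_{v\in W_O}1/(x+v)$, a formal expression whose denominators cancel below. The orbit $O$ contributes to $\Psi_{g'}/\Psi^2$ the factor
\[
 1+\frac{A_O^2}{1+A_O^2}\,(\varepsilon\kappa_O+\delta\omega_O+\varepsilon\delta\kappa_O\omega_O).
\]
So the coefficient of $\varepsilon\delta$ is the product of the coefficients of $\varepsilon$ and of $\delta$, which evaluates to zero, plus
\[
 \sum_O\frac{\kappa_O\omega_OA_O^2}{(1+A_O)^4}
 =\sum_{|O|=1}\frac{s^2x^2(1+x)^2}{(1+tx)^4}+\sum_{|O|=2}\frac{s^4c^2U(1+c+U)^2}{(1+c+t^2U)^4}.
\]
As $4\mid n$, we have $m=1$, and Lemma~\ref{lem:short} gives the value $e\,s^4$. Thus $\chi_4=e$, and $\chi_{4l}=0$ for $l\ge2$. Together with \eqref{eq:two} this yields $f(t)=e(s^2+s^4)=e(t^2+t^4)$.\qed

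\section{The exceptional dimensions}\label{sec:dimensions}

We now decide when $e$ can be nonzero. This concerns the Adams spectral sequence of $\RP$, which is studied in \cite{CLM}; see also Minami \cite{Mi} for $\RP\wedge\RP$. We claim no novelty for the answer, but we give a proof in the form that we need.

\begin{proposition}\label{prop:dimensions}
There is an $\alpha\in\pi_n^S(\RP)$ with $e(\alpha)=1$ if and only if $n\in\{1,3,7\}$, or $n$ is as in \eqref{eq:ab} with
\[
 a=1,\qquad\text{or}\qquad b\le4,\qquad\text{or}\qquad a=b\le6 .
\]
\end{proposition}

We use three standard results.
\begin{compactitem}
\item There is a stable map $\lambda:\RP\to S^0$ through which every stable map from a connected finite complex to $S^0$ factors. It raises Adams filtration by one and sends $\hat h_a$ to $h_a$ (Kahn \& Priddy \cite{KP}).
\item $d_2h_j=h_0h_{j-1}^2\ne0$ for $j\ge4$ (Adams \cite{Ad}).
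\item The class $h_a^2$ survives if and only if $a\le6$ \cite{MT,BJM,LWX,HHR}.
\end{compactitem}

\subsection{Existence}

For $a\le3$ the manifold $\RP^{2^a-1}$ is parallelizable, so its fundamental class is stably spherical. This covers $n=1,3,7$. Composing with the Hopf maps $\eta,\nu,\sigma$ covers $b\le3$.

For $a=b\le6$, lift an element detected by $h_a^2$ through $\lambda$. The lift has filtration one, so by $(*)$ it is detected by $\hat h_ah_a$.

\smallskip\noindent\emph{The case $a=1$, $n=2^b\ge16$.}
Mahowald \cite{M77} constructed a stable map $\phi:X\to S^0$ whose mapping cone has $\Sq^n\iota\ne0$ for the bottom class $\iota$. By Brown \& Peterson \cite{BP}, $X$ is the $(7n/8)$-fold suspension of the Brown--Gitler spectrum $B(n/16)$. Its top cohomology group is $H^{n-1}(X)=\F$.

The map $B(k)_{2k}(Y)\to H_{2k}(Y)$ is onto for every space $Y$ \cite{BG}. So the dual $X^*=\Sigma^nDX$ has a map to $\RP$ that is nonzero on $x^{n/8}=\Sq^{n/16}\cdots\Sq^1x$, and hence on $x$. Let $\alpha$ be the composite $S^n\to X^*\wedge X\to\RP\wedge S^0$. Its mapping cone maps to the smash product of $\RP$ with the cone of $\phi$, where
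\[
 \Sq^n(x\otimes\iota)=x\otimes\Sq^n\iota+\Sq^1(x\otimes\Sq^{n-1}\iota).
\]
By duality the first summand pulls back to the class of the new cell, while $x\otimes\Sq^{n-1}\iota$ pulls back to zero. Thus $e(\alpha)=1$.

\smallskip
For the two remaining cases we take from Toda \cite{To} that $2\sigma^2=\eta\sigma^2=\nu\sigma=0$, that multiplication by $\eta$ is injective on $\pi_{16}^S$, and that $2\sigma$ desuspends to $S^7$.

\smallskip\noindent\emph{The case $(a,b)=(2,4)$.}
Stably $\RP^3\simeq\RP^2\vee S^3$, and the $4$-cell is attached by $(\gamma,2)$ for some $\gamma\in\pi_3^S(\RP^2)$. As $\eta\sigma^2=0$, the element $\gamma\sigma^2$ comes from some $\xi\in\pi^S_{16}$ on the bottom cell. Then $\eta\xi=\lambda\gamma\sigma^2\in\pi_3^S\cdot\sigma^2=0$, so $\xi=0$. Hence $\sigma^2$ on the $4$-cell lifts to some $\alpha\in\pi_{18}^S(\RP^4)$.

The image of $\alpha$ in $S^3\cup_2e^4$ has filtration at most $2$. Since $h_0h_3^2\ne0$, the class $h_3^2$ on the top cell does not lift to $\Ext^2$, so the filtration is $1$. For degree reasons this means $\Sq^{16}x^3\ne0$ in the mapping cone.

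\smallskip\noindent\emph{The case $(a,b)=(3,4)$.}
Let $X=S^7\cup_{2\sigma}e^{15}$. The stable map $\sigma:S^7\to S^0$ extends over $X$, and the extension lifts to a map $X\to\RP$ that is nonzero on $x^7$. Also, $\sigma$ on the top cell lifts to $\pi_{22}^S(X)$. In the Adams spectral sequence of $X$ we have $d_2[15]=h_0h_3[7]$, so $h_3[15]$ and $h_4[7]$ both have differential $h_0h_3^2[7]\ne0$. The lift is therefore detected by their sum, and its image in $\pi^S_{22}(\RP)$ has $\Sq^{16}x^7\neq0$ in its mapping cone.

\subsection{Non-existence}

Let $e(\alpha)=1$. If $n$ is odd, then $\lambda\alpha$ has Hopf invariant one, so $n\in\{1,3,7\}$. If $a=b$, then $\lambda\alpha$ is detected by $h_a^2$, so $a\le6$. It remains to exclude $2\le a<b$ with $b\ge5$.

\smallskip\noindent\emph{A spherical class in $\RP\wedge\RP$.}
The Thom space of $\nu$ over $BV_0$ is $\RP\wedge\RP$, with generators $x$ and $y=x+c$. Let $\gamma\in\pi_n^S(\RP\wedge\RP)$ be the transfer of $j_2\alpha$. By Lemma~\ref{lem:short} and the double coset formula, $\ev{x^iy^j,\gamma}$ is the coefficient of $U^mc^{n-2m}$ in $x^iy^j+x^jy^i$. This is zero if $\min(i,j)>m$. If $\min(i,j)=m-l$, then by Waring's formula it is
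\[
 \binom{2^b-2^a+l}{l}+\binom{2^b-2^a+l-1}{l-1},
\]
which is odd only for $l=0$. So $\zeta:=\hat h_a\otimes\hat h_b+\hat h_b\otimes\hat h_a$ is a permanent cycle.

For $b=a+1$ we change $\zeta$. The homology of $\RP\times\RP$ is a divided power algebra on $\xi_1,\xi_2$. The substitution $\xi_2\mapsto\xi_1+\xi_2$ is induced by a self-map, and it sends $\xi_1^{[m]}\xi_2^{[2m+1]}+\xi_1^{[2m+1]}\xi_2^{[m]}$ to its first summand. So in this case we may take the permanent cycle $\zeta:=\hat h_a\otimes\hat h_b$.

For $j\ge4$, the only possible nonzero value of $d_2\hat h_j$ allowed by $(*)$ is $\hat h_{j-1}h_{j-1}h_0$, and applying $\lambda$ shows that it is attained. For $j\le3$ we have $d_2\hat h_j=0$. Hence $d_2\zeta=h_0z$ with
\[
 z=(\hat h_a\otimes\hat h_{b-1})h_{b-1}+(\hat h_{a-1}\otimes\hat h_b)h_{a-1}.
\]
Here the second summand is present only for $a\ge4$, and for $b\ge a+2$ the mirror images of the summands are to be added. We will show $h_0z\ne0$, which is a contradiction.

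\smallskip\noindent\emph{Reduction to additive polynomials.}
Let $\mathcal E\subset\mathcal A$ be the exterior algebra on the Milnor primitives $Q_k$. Then $\mathcal A/\!/\mathcal E$ is $\mathcal A$ with doubled degrees. For $H=\widetilde H^*(\RP\wedge\RP)$ consider the Cartan--Eilenberg spectral sequence
\[
 E_2^{i,j}=\Ext^i_{\mathcal A/\!/\mathcal E}\big(\Tor^{\mathcal E}_j(\F,H),\F\big)\ \Longrightarrow\ \Ext^{i+j}_{\mathcal A}(H,\F).
\]
The class $z$ comes from $E_2^{1,0}$, indeed from the quotient of $H$ spanned by the elements $xyg^2$ with $g\in\F[x,y]$. Its product with $h_0$ in $E_2^{1,1}$ is its pull-back along the map $\Tor_1\to\Tor_0$ given by $\sum Q_k\otimes u_k\mapsto u_0$. No differential enters $E^{1,1}$, so it suffices to show that this pull-back is nonzero.

Consider the following $\mathcal A$-submodule of $\F[x,y,T]$, where $T$ has degree $1$:
\[
 J:=\Big\{G=\sum_{k\ge0}g_kT^{2^k}:\ g_k\in\F[x,y],\ \ G|_{T=x}=G|_{T=y}=0\Big\}.
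\]
The formula $G\mapsto\sum Q_k\otimes xyg_k^2$ maps $J$ to $\Tor_1^{\mathcal E}(\F,H)=\ker(\overline{\mathcal E}\otimes_{\mathcal E}H\to H)$. This map turns $\Sq^i$ into $\Sq^{2i}$. Indeed, by the rule $\Sq^jQ_k=Q_k\Sq^j+Q_{k+1}\Sq^{j-2^{k+1}}$, the defect is $\sum Q_k\otimes x^2y^2g_k'^2$, where $G'=\sum g_k'T^{2^k}=\Sq^{i-1}G$, and
\[
 \sum_kQ_k\otimes x^2y^2g_k'^2=\sum_kQ_k\otimes Q_0(xy^2g_k'^2)=Q_0\otimes y^2(G'|_{T=x})^2=0.
\]

Put $p=2^{a-1}$ and $q=2^{b-2}$, so that $2\le p\le q$ and $q\ge8$. The pull-back of $z$ to $\Ext^1_{\mathcal A}(J,\F)$ can be evaluated on any relation $\sum_{i\ge1}\Sq^iG_i=0$ in $J$. Its value is the coefficient of $x^{p-1}y^{q-1}T$ in $G_q$, plus, if $p\ge8$, the coefficient of $x^{p/2-1}y^{2q-1}T$ in $G_{p/2}$. For $p<q$ the coefficients of the mirror monomials are added. We need a relation with value $1$.

\smallskip\noindent\emph{The relation.}
The module $J$ contains
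\[
 \Pi:=T(T+x)(T+y)(T+x+y)=T^4+(x^2+xy+y^2)T^2+xy(x+y)T.
\]
Let $\cSq^l$ denote the conjugate squares, so that $\cSq^ly^j=\binom{2l+j}ly^{j+l}$. For $u\in\F[x,y]$ and $G\in J$ of degree less than $q$ we have
\begin{equation}\label{eq:relation}
 \sum_{l=0}^q\Sq^{q-l}\big(\cSq^lu\cdot G\big)=u\,\Sq^qG=0.
\end{equation}
If $p<q$, take $u=y^{q-3}$ and $G=x^{p-2}\Pi$. Then $\cSq^qu=0$, so \eqref{eq:relation} is a relation of the required form.

If $p=q$, take $u=x^2y^{q-2}$ and $G=x^{q-5}\Pi$. Lucas' theorem gives $\cSq^qu=x^qy^q$. Since $x^3\Pi=\Sq^2(x\Pi)+\Sq^1(xy\Pi)$, we can replace the term $l=q$ by $\Sq^2(x^{2q-7}y^q\Pi)+\Sq^1(x^{2q-7}y^{q+1}\Pi)$.

In both cases $G_q=uG$ contains $x^{p-1}y^{q-1}T$, and for $p<q$ it does not contain the mirror monomial. The coefficient of $T$ in each $G_i$ is divisible by $x^{p-2}y^{q-2}$, so $G_{p/2}$ contributes nothing. The value is therefore $1$. This proves Proposition~\ref{prop:dimensions}.\qed

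\section{Cubical polytopes by modification and glueing}\label{sec:polytopes}

Babson \& Chan obtain PL spheres from immersions by thickening a subcomplex. Schwartz \& Ziegler point out that this step is hard to carry out for convex polytopes, and they get around it for $d=4$. We work in the normal fan instead. We prescribe only the bordism class of the immersion, whereas they prescribe its PL type.

\subsection{Adapters in every class}

The following is the cubical counterpart of the classes of polytopes that are glued in \cite[Sect.~5]{Zi}.

\begin{definition}[Cubical adapters]
A \emph{cubical adapter} is a cubical $d$-polytope with at least two facets that are projectively equivalent to $[-1,1]^{d-1}$.
\end{definition}

Every cubical zonotope is an adapter.

\begin{theorem}\label{thm:realize}
For every $d\ge2$ and every $\alpha\in\pi_{d-1}^S(\RP)$ there is a cubical adapter $P$ of dimension $d$ with $\alpha(\partial P)=\pm\alpha$.
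\end{theorem}

\begin{proof}
We construct the support function of $P$. Functions on $S^n$ are identified with positively homogeneous functions on $\R^d$.

\smallskip\noindent\emph{Bumps.}
For a basis $\lambda_0,\dots,\lambda_n$ of linear forms put $\gamma=\lambda_0-|\lambda_1|-\dots-|\lambda_n|$, and call $\beta=\frac12(\gamma+|\gamma|)$ a \emph{bump}. (It is modelled on the capping of a cube facet, as in \cite{Jo}.) Its support in $S^n$ can be an arbitrarily small neighbourhood of any given point.

Represent $\alpha$ by a smooth immersion, with wall system $(X,\pi,L,\tau)$, where $\tau$ is the tautological section. Cover the compact set $\{|\tau|\le1\}$ by finitely many open sets $X_i$ with two properties.
\begin{compactitem}
\item The map $\pi$ is injective on a neighbourhood of the compact set $\overline{X_i}$, and it maps $X_i$ onto $\{\beta_i>0\}$ for a bump $\beta_i$, with data $\lambda_{ij}$ and $\gamma_i$.
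\item In a trivialization of $L$, the section $\tau$ varies by less than $\frac14$ on $\overline{X_i}$.
\end{compactitem}
Let $\tilde\beta_i$ be $\beta_i\circ\pi$ on $X_i$ and zero elsewhere. Choose constant sections $c_i$ of $L$ over $\overline{X_i}$ with $|c_i-\tau|<\frac12$, and put
\[
 \ell:=\sum_ic_i\tilde\beta_i .
\]
This section has compact support. Where $|\tau|\ge\frac12$, all its nonzero summands have the sign of $\tau$, so $|\ell|=\sum|c_i|\tilde\beta_i$ there. Moreover $\ell$ has no zero with $\frac12\le|\tau|\le1$. Thus $\ell$ defines a wall system on $X'=\{|\tau|<1\}$, and the linear homotopy to $\tau$ shows that its class is $\alpha$.

\smallskip\noindent\emph{General position.}
The \emph{wall functions} are, in this order,
\begin{compactenum}[(1)]
\item the coordinates $z_1,\dots,z_d$ and the forms $\lambda_{ij}$ with $j\ge1$,
\item the functions $\gamma_i$, and
\item the locally defined functions $\ell\circ\pi^{-1}$, one for each sheet of $X'$.
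\end{compactenum}
Each function of type (1) or (2) is linear on the cones of the fan cut out by its predecessors. By perturbing the forms $\lambda_{ij}$, $j\ge0$, we arrange that each of them after $z_d$ is nonzero on all rays of that fan. Let $\Sigma$ be the fan cut out by all of them.

Every point of $X'$ lies in some $X_i$, and distinct points of a fibre of $\pi$ lie in no common $X_i$. So the values of $\ell$ at the points of a fibre in $X'$ can be varied independently by varying the $c_i$. By Sard's theorem we can choose the $c_i$ such that the following holds for all $z\ne0$: the functions of type (3) that vanish at $z$ are linearly independent on the cone of $\Sigma$ that has $z$ in its relative interior.

Now let $\varphi_1,\dots,\varphi_k$ be the wall functions that vanish at a point $z\ne0$, in order. Near $z$ they have the form
\[
 \varphi_j=\mu_j+\sum_{i<j}a_{ij}|\varphi_i|
\]
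with linear forms $\mu_j$. The common zero set of $\varphi_1,\dots,\varphi_j$ is locally that of $\mu_1,\dots,\mu_j$, so our choices make the $\mu_j$ linearly independent. The triangular substitution $(\varphi_j)\mapsto(\mu_j)$ is a bijection of $\R^k$ that is linear on each orthant. Hence near $z$ the walls cut out a fan isomorphic to the normal fan of a $k$-cube, times $\R^{d-k}$.

\smallskip\noindent\emph{The polytope.}
For small $\varepsilon>0$ consider the continuous piecewise linear function
\[
 h(z):=\sum_{j=1}^d|z_j|+\sum_i\sum_{j\ge1}|\lambda_{ij}(z)|\ +\ \varepsilon\sum_i|\gamma_i(z)|\ +\ \varepsilon^2\sum_{u\in\pi^{-1}(z)}|\ell(u)| ,
\]
where the last sum runs over the preimages in all of $X$. The sheets with $|\tau|>\frac12$ contribute only linear combinations of bumps. So near any point $h$ is a linear form plus a linear combination of $|\varphi_1|,\dots,|\varphi_k|$.

At a point on exactly one wall, the coefficient of $|\varphi_1|$ is $1+O(\varepsilon)$, $\varepsilon+O(\varepsilon^2)$, or $\varepsilon^2$, according to the type of the wall. By compactness these estimates are uniform. For small $\varepsilon$, then, $h$ is strictly convex across every wall, and it is positive on $S^n$. Thus it is the support function of a $d$-polytope $P$ whose normal fan is cut out by the walls.

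The local structure of the fan shows that all proper faces of $P$ are combinatorial cubes. No wall other than those of $z_1,\dots,z_{d-1}$ passes through $\pm(0,\dots,0,1)$, since always $k\le d-1$. The two corresponding facets are translates of $[-1,1]^{d-1}$, so $P$ is an adapter.

\smallskip\noindent\emph{The class.}
The boundary of $P$ and the normal fan have isomorphic barycentric subdivisions. Under the resulting homeomorphism $\partial P\cong S^n$, the $k$ directions of a $k$-face correspond to the $k$ walls through its normal cone. So $\Delta_1\to\partial P$ becomes the immersion of the walls, and the two sides of each sheet are matched. An immersion determines the germ of its wall system along the zero set, up to a change of section that preserves signs. Such a change is realized by a linear homotopy.

Therefore $\alpha(\partial P)$ is the sum of the classes of the walls. Those of types (1) and (2) are given by real functions on all of $S^n$, which can be deformed to the constant $1$. Those of type (3) together contribute $\alpha$.
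\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $\Lambda_d$ is an affine lattice. The dimensions in Proposition~\ref{prop:dimensions} are exactly those with $o_d\ne0$, and in these dimensions Theorem~\ref{thm:parity} reads $f\equiv e\,o_d$. In all others $e=0$. So $\fset(\mathcal S_c^{d-1})\subseteq\Lambda_d$.

Conversely, zonotopes span the even part of $\Lambda_d$, by Lemma~\ref{lem:even}. If $o_d\ne0$, this part has index $2$. Theorem~\ref{thm:realize}, applied to a class with $e=1$, then gives an adapter whose $f$-vector lies in the other coset.
\end{proof}

\subsection{The semigroup of adapters}

Two polytopes with projectively equivalent facets can be glued along these facets after a projective transformation, so that the union is convex and all other proper faces are retained; see \cite[Sect.~3.2]{RG}. The result of glueing two adapters keeps one standard facet from each, so it is again an adapter. As in \cite{Zi}, the $f$-vectors of the adapters thus form a semigroup, with the addition
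\[
 f\boxplus f':=f+f'-f^\circ,\qquad f^\circ(t):=(2+t)^n+t^n\in\Lambda_d .
\]
The proof of Theorem~\ref{thm:main} used only adapters, so this semigroup spans $\Lambda_d$.

\begin{corollary}
There is a translate of a $\lfloor d/2\rfloor$-dimensional polyhedral cone in $\CDS_d$ in which the $f$-vectors of cubical $d$-polytopes are exactly the points of $\Lambda_d$.
\end{corollary}

\begin{proof}
Choose finitely many adapters $P_i$ such that the vectors $v_i=f(P_i)-f^\circ$ generate the group $\Lambda_d-f^\circ$. Each element of this group in the cone spanned by the $v_i$ is a nonnegative integer combination of the $v_i$ plus one of finitely many remainders. Write the remainders as integer combinations with coefficients larger than $-M$. After translation by $M\sum v_i$, all these elements are positive integer combinations of the $v_i$, and so they are realized by glueing.
\end{proof}

\subsection{Consequences}

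The numbers $f_0-2^n$ of the adapters form an additive semigroup of positive integers, and so do the numbers $f_n-2$. Such a semigroup contains all large multiples of its greatest common divisor, which we can read off from $\Lambda_d$.

\begin{corollary}
Let $d\ge4$.
\begin{compactenum}[\rm(a)]
\item The vertex numbers of cubical $d$-polytopes are even, and they include all sufficiently large even numbers.
\item For $d\in\{4,5,7,8,15,31,63,127\}$, the facet numbers of cubical $d$-polytopes include all sufficiently large integers. For all other $d$ they are even, and they include all sufficiently large even numbers.
\end{compactenum}
\end{corollary}

For even $d$, part (a) is due to Blind \& Blind \cite{BB} and Sj\"oberg \& Ziegler \cite{SjZ}, who also used glueing.

\end{document}
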